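\documentclass[a4paper,11pt]{scrartcl}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{bsp}[thm]{Example}
\newtheorem{rk}[thm]{Remark}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}\newcommand{\cO}{\mathcal O}\newcommand{\cA}{\mathcal A}
\newcommand{\cS}{\mathcal S}\newcommand{\cG}{\mathcal G}\newcommand{\cR}{\mathcal R}
\newcommand{\fI}{\mathfrak I}\newcommand{\ft}{\mathfrak t}\newcommand{\fq}{\mathfrak q}
\newcommand{\fl}{\mathfrak l}\newcommand{\fz}{\mathfrak z}\newcommand{\fa}{\mathfrak a}
\newcommand{\N}{\mathrm N}\newcommand{\cyc}{\chi_{\mathrm{cyc}}}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ind}{Ind}
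\DeclareMathOperator{\Fitt}{Fitt}\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Eis}{Eis}

\title{Zeta elements in Kummer extensions of prime exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $p$ be an odd prime and $\kappa$ any number field linearly disjoint from $\Q(\mu_p)$. We prove that the obstruction to the equivariant Tamagawa Number Conjecture at $s=0$ for $\kappa(\mu_p,\sqrt[p]{a_1},\dots,\sqrt[p]{a_m})/\kappa(\mu_p)$ has order dividing $p-1$ and is determined by the subextensions of degree $p$. This proves Chinburg's third conjecture for all such extensions. It also proves the $(p-1)$-th power of the Fitting ideal formula conjectured by Burns, Kurihara and Sano, with no condition on the set of places $S$. These results follow from an unconditional theorem on all abelian $p$-extensions of number fields that contain a CM field.
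\end{abstract}

\section{Introduction and statement of main results}

Tate \cite[Ch.~II, Thm.~6.8]{Tate} proved Stark's Conjecture for all rational-valued characters. The integral refinements due to Chinburg \cite{Chi}, Rubin \cite{Rub}, and Burns, Kurihara and Sano \cite{BKS} also require congruences between the invariants attached to different characters. They have remained open for most extensions to which Tate's theorem applies, including Kummer extensions of exponent $p$. For these, Bullach and Mac\'ias Castillo \cite{BM} proved the Rubin--Stark Conjecture when so many Euler factors are removed that the Rubin--Stark elements of the degree-$p$ subfields are each divisible by a sufficient power of $p$. In this article we prove congruences between the leading terms themselves.

Let $K/k$ be a finite abelian extension of number fields with group $G$. Let $(S,V,T)$ be a Rubin datum in the sense of \cite{BM}. Thus $S$ is a finite set of places containing the infinite and the ramified ones, $V\subsetneq S$ consists of places that split completely, and $T$ is a finite set, disjoint from $S$, for which $\cO_{K,S,T}^\times$ is torsion-free. We write $C^\bullet_{K,S,T}$ for the Weil-\'etale complex and $z_{K/k,S,T}$ for the zeta element of \cite[Prop.~2.4, Def.~3.5]{BKS}. The equality
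\[
\Z[G]\cdot z_{K/k,S,T}=\fI_{K/k}\cdot\Det_{\Z[G]}(C^\bullet_{K,S,T})
\]
defines an invertible $\Z[G]$-submodule $\fI_{K/k}$ of $\R[G]$, which is independent of $S$ and $T$. The equivariant Tamagawa Number Conjecture (eTNC) at $s=0$ asserts that $\fI_{K/k}=\Z[G]$.

By the proof of \cite[Thm.~7.5]{BKS}, the Rubin--Stark element and the integral dual Selmer group satisfy
\begin{equation}\label{image}
\im(\varepsilon^V_{K/k,S,T})=\fI_{K/k}\cdot\Fitt^{|V|}_{\Z[G]}(\Sel_{K,S,T})^\#.
\end{equation}
Burns, Kurihara and Sano conjecture that the factor $\fI_{K/k}$ can be omitted \cite[Conj.~7.3]{BKS}. The Rubin--Stark Conjecture asserts that the left hand side lies in $\Z[G]$.

For $j$ prime to $|G|$, let $[j]$ be the automorphism of $\R[G]$ induced by $\sigma\mapsto\sigma^j$. Our first main result is the following.

\begin{thm}\label{main1}
Let $p$ be an odd prime, $k$ a number field that contains a CM field, and $K/k$ an abelian $p$-extension of exponent $q>1$. Then
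\[
\prod_{j\in(\Z/q)^\times}[j]\,\fI_{K/k}=\Z[G].
\]
\end{thm}

We do not assume Stark's Conjecture, Leopoldt's Conjecture or the vanishing of a $\mu$-invariant. There is no condition on the ramification of $K/k$ or on the decomposition of $p$ in $k$. When Tate's theorem applies, the factors in this product coincide and we obtain our second main result.

\begin{thm}\label{main2}
In Theorem \ref{main1}, suppose that $q=p$. Suppose also that $K$ is Galois over a subfield $\kappa$ of $k$, and that each character of $G$ induces a rational-valued character of $\Gal(K/\kappa)$. Then the following claims are valid.
\begin{enumerate}[label=(\alph*)]
\item One has $\fI_{K/k}^{\,p-1}=\Z[G]$.
\item The eTNC holds for $K/k$ if and only if it holds for each subextension $L/k$ of degree $p$.
\end{enumerate}
\end{thm}

\begin{bsp}\label{kummer}
Let $\kappa$ be any number field with $[\kappa(\mu_p):\kappa]=p-1$, and let $a_1,\dots,a_m$ be independent in $\kappa^\times/(\kappa^\times)^p$. Put $k=\kappa(\mu_p)$ and $K=k(\sqrt[p]{a_1},\dots,\sqrt[p]{a_m})$. Then $k$ contains the CM field $\Q(\mu_p)$, and $\Gal(k/\kappa)$ acts on $G$ through all the maps $[j]$. So Theorem \ref{main2} applies.
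\end{bsp}

\begin{cor}\label{cor}
Let $K/k$ be as in Theorem \ref{main2}.
\begin{enumerate}[label=(\alph*)]
\item Chinburg's third conjecture holds for $K/k$, that is, $\Omega(K/k,3)=0$.
\item For every Rubin datum one has
\[
\im(\varepsilon^V_{K/k,S,T})^{p-1}=\big(\Fitt^{|V|}_{\Z[G]}(\Sel_{K,S,T})^\#\big)^{p-1}.
\]
\item If the eTNC holds for the subextensions of degree $p$, then the conjectures of Rubin and of Burns--Kurihara--Sano hold for $K/k$ and every Rubin datum.
\end{enumerate}
\end{cor}

\begin{proof}
Claims (b) and (c) follow from (\ref{image}). By \cite{BF98}, claim (a) holds if $\Det_{\Z[G]}(C^\bullet_{K,S,T})\cong\fI_{K/k}^{-1}$ is free. By Tate's theorem $\fI_{K/k}$ lies in $\Q[G]$. Since it has finite order, it becomes trivial over the maximal order. Its class thus lies in the kernel group $D(\Z[G])$, which is a $p$-group \cite[(50.18)]{CR}. The class is also killed by $p-1$, so it vanishes.
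\end{proof}

\begin{rk}
We do not prove the full eTNC in Example \ref{kummer}. The proof of Theorem \ref{main2} shows that what remains is one root of unity $\delta_L\in\mu_{p-1}(\Z_p)$ for each subextension $L/k$ of degree $p$, and we do not show that $\delta_L=1$. By comparison, Tate's theorem only places $\fI_{K/k}$ in a finite group whose $p$-primary part has unbounded exponent as $m$ grows. The reduction to degree $p$ in \cite{BM} needs a weaker input, but it requires $|S|-|V|$ to be at least $(p-1)(m-1)+3$ minus the $p$-rank of a ray class group of $k$.
\end{rk}

We now outline the argument. We prove a $p$-adic class number formula for derivatives of $p$-adic zeta functions in tamely ramified directions. It is an identity of polynomials, and for suitable tame primes the factors of the regulator are irreducible. Unique factorisation then separates the individual characters. This gives an equivariant main conjecture over $kE$, for any imaginary quadratic field $E$ in which $p$ splits. To descend to $k$, we remove the ramification by a dihedral base change and then use a CM abelian variety that need not be ordinary at $p$.

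Several ingredients are adapted from earlier work. Our Eisenstein class is a variant of that of Kings and Sprang \cite{KS1}, computed with a Thom form in the manner of \cite{BCG}. The local cocycles and the derivative formula in \S\,\ref{stick} are those used for totally real fields by Dasgupta and Spie{\ss} \cite{DS}. Lemma \ref{origin} is modelled on Colmez's residue formula \cite{Col}. Ultraprimes are taken from Sweeting \cite{Swe}, and Lemma \ref{selmer}\,(b) is the usual argument of Kolyvagin (cf.\ \cite{MR}).

\section{Zeta elements}

We fix an odd prime $p$ and an isomorphism $\C\cong\C_p$. We regard elements of abelian group algebras as functions on characters. For a finite abelian extension $L/F$ with group $H$, write $z_{L/F,S,T}=\lambda_{L/F}\cdot\fz$, where $\fz$ is a basis of $\Z_p\otimes\Det_{\Z[H]}(C^\bullet_{L,S,T})$. The element $\lambda=\lambda_{L/F}$ is well defined modulo $\Z_p[H]^\times$.

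Let $K/F$ be an abelian $p$-extension with group $G$ of exponent $q>1$. Let $\epsilon$ be a quadratic character of $G_F$, with fixed field $F_\epsilon$. Using $\lambda_{K/F}$ and $\lambda_{KF_\epsilon/F}$, we put
\[
\nu_{K/F}(\chi)=\prod_{j\in(\Z/q)^\times}\lambda(\chi^j),\qquad
\nu^\epsilon_{K/F}(\chi)=\prod_{j\in(\Z/q)^\times}\lambda(\chi^j\epsilon)\qquad(\chi\in\widehat G).
\]

\begin{lem}\label{lambda}
The following claims are valid.
\begin{enumerate}[label=(\alph*)]
\item For a finite Galois extension $N/F_0$ there is a homomorphism $\lambda$ from its virtual characters to $\C_p^\times$ such that, for each intermediate abelian extension $L/F$, the function $\chi\mapsto\lambda(\Ind_F^{F_0}\chi)$ represents $\lambda_{L/F}$.
\item The product of the values of $\lambda_{L/F}$ on a Galois orbit of characters lies in $\Z_p^\times$.
\item The equality in Theorem \ref{main1} holds for $K/F$ if and only if $\nu_{K/F}\in\Z_p[G]^\times$.
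\item Let $\nu$ be $\nu_{K/F}$ or $\nu^\epsilon_{K/F}$. If $\nu^2\in\cO[G]$ for a valuation ring $\cO$ that dominates $\Z_p$, then $\nu\in\Z_p[G]^\times$.
\end{enumerate}
\end{lem}

\begin{proof}
Claim (a) is the functoriality of equivariant Tamagawa numbers \cite[Prop.~4.1]{BF01}.

For the rest, choose $\fz$ in $\Det_{\Z[H]}(C^\bullet_{L,S,T})$. Then $\fI_{L/F}=\lambda\fa$ for an invertible ideal $\fa$ prime to $p$. Apply the analytic class number formula to all intermediate fields of $L/F$. It shows that the product of $\lambda$ over the orbit of $\chi$ is $\pm\N(\chi(\fa))^{-1}$. This proves (b). It also shows that the product in Theorem \ref{main1} lies in $\Q[G]$ and is trivial away from $p$, which proves (c).

If $p$ divides the order of $\chi$, then the sign above is positive because $\lambda\in\R[H]$, and $\N(\chi(\fa))\equiv1\bmod p$. Hence $\nu$ is an element of $\Q_p[G]$ with values in $1+p\Z_p$, and this persists for any choice of $\fz$. In (d) we therefore have $\nu^2\in\Z_p[G]^\times$, and $\nu$ is a limit of powers of $\nu^2$.
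\end{proof}

\begin{rk}
The eTNC at $s=0$ is known for fields abelian over $\Q$ \cite{BG,Fla} and in many cases for abelian extensions of imaginary quadratic fields \cite{Ble,BH}. Its minus part for abelian CM extensions of totally real fields is known at odd primes \cite{DK,BBDS}. Johnston and Nickel \cite{JN} treat totally real extensions whose characters are virtual permutation characters, under hypotheses that include Leopoldt's Conjecture. None of these results covers Example \ref{kummer} for general $\kappa$.
\end{rk}

In \S\,\ref{final} we deduce both main theorems from the following result.

\begin{prop}\label{cases}
Let $K/F$ be as above.
\begin{enumerate}[label=(\roman*)]
\item If $F$ contains an imaginary quadratic field in which $p$ splits, then $\nu_{K/F}\in\Z_p[G]^\times$.
\item Suppose that $F$ contains a CM field, that $K/F$ is unramified, that all $p$-adic places split completely in $KF_\epsilon/F$, and that $F_\epsilon\not\subset F(\mu_p)$. Then $\nu^\epsilon_{K/F}\in\Z_p[G]^\times$.
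\end{enumerate}
\end{prop}

\section{Eisenstein classes}

Fix a CM field $M$ with a CM type, and a finite extension $F$ of $M$. Let $\Sigma$ be the set of embeddings $F\to\C\cong\C_p$ that extend a member of the type. We identify $\Sigma$ with the set of infinite places and put $n=|\Sigma|$. Let $P$ be the set of $p$-adic places induced by $\Sigma$. We write
\[
\cO_P=\prod_{v\in P}\cO_v,\qquad \N_\Sigma=\prod_{\sigma\in\Sigma}\sigma,\qquad \log_\sigma=\log_p\circ\,\sigma .
\]
Characters of $G_F$ are viewed as id\`ele class characters, with uniformisers corresponding to Frobenius elements. Groups act on functions and forms by pull-back. From now on, $S$ denotes a set of finite places.

\subsection{The class of the origin}

Let $R\subset\C_p$ be a sufficiently large complete discrete valuation ring with residue field $\overline{\mathbb F}_p$. Then there is an abelian scheme $\cA/R$ with an $\cO_F$-action and $\cA(\C)=\C^\Sigma/\cO_F$. Its formal group $\widehat\cA=\operatorname{Spf}B$ has torsion subgroup $F_P/\cO_P$. Let $\Omega$ be the $B$-module of $n$-forms on $\widehat\cA$.

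Over $\cO_{\C_p}$, the $\cO_P$-module $\Hom(\widehat\cA,\widehat{\mathbb G}_m)$ is free of rank one. We fix a generator and write $e_x$ for its multiple by $x\in\cO_P$. By the Hodge--Tate decomposition, $e_x=\exp(\sum_\sigma\sigma(x)t_\sigma)$ for a basis $(t_\sigma)$ of the logarithms of $\widehat\cA$. Put $dt=\bigwedge_\sigma dt_\sigma$.

Call a function on $\cO_P$ \emph{$\Sigma$-analytic} if it is locally a power series in the $\sigma(x)$ for $\sigma\in\Sigma$. By \cite[Thm.~C]{KS2}, the map $\mu\mapsto\int e_x\,d\mu(x)$ is a topological isomorphism from the dual of the space of $\Sigma$-analytic functions to the ring $\mathcal B$ of rigid functions on the generic fibre of $\widehat\cA$. We write $f\mapsto\mu_f$ for its inverse. Multiplication by $t_\sigma$ is dual to $\partial/\partial\sigma(x)$, and $\partial/\partial t_\sigma$ is dual to multiplication by $\sigma(x)$.

For a character $\eta$ whose restriction $\eta_P$ to $\cO_P^\times$ is $\Sigma$-analytic, put
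\[
\xi_\eta(f\,dt)=\int_{\cO_P^\times}\eta_P(x)^{-1}\N_\Sigma(x)^{-1}d\mu_f(x).
\]
Then $\xi_\eta\circ\gamma^*=\eta_P(\gamma)^{-1}\xi_\eta$ for $\gamma\in\cO_P^\times$. Since $B$ is bounded in $\mathcal B$, the map $\xi_\eta$ is bounded on $\Omega$ and varies continuously with $\eta_P$, uniformly on $\Omega$.

By the \emph{ordinary case} we mean that $M$ is imaginary quadratic and $p$ splits in $M$. Then $\widehat\cA\cong\widehat{\mathbb G}_m^n$, so $B$ is the ring of $R$-valued measures on $\cO_P$. Moreover $\Omega=B\sqrt D\,dt$, where $\sqrt D=\det(\sigma(x_i))$ for a $\Z_p$-basis $(x_i)$ of $\cO_P$. In this case $\xi_\eta/\sqrt D$ is defined and integral for every continuous $\eta$ with values in a complete $R$-algebra.

Let $[0]\in H^n(\cO_P^\times,\Omega)$ be the equivariant cycle class of the origin of $\operatorname{Spec}B$, where $\cO_P^\times$ is regarded as a discrete group.

\begin{lem}\label{origin}
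One has $\xi_1([0])=\pm\prod_{v\in P}(1-\N v^{-1})\cdot\bigwedge_{\sigma\in\Sigma}\log_\sigma$ and $\xi_1(\Omega)\subset R[1/p]$.
\end{lem}

\begin{proof}
The $t_\sigma$ cut out the torsion points of the generic fibre transversally. The Koszul complex $\mathcal K$ of $(t_\sigma)$ over $\mathcal B$ is therefore an equivariant resolution of the ring of functions on the torsion points. Its term in degree $-n$ is $\mathcal B\,dt$. Up to sign, the image of $[0]$ is the composite
\[
\C_p\longrightarrow\mathcal B/(t_\sigma)\simeq\mathcal K\longrightarrow\mathcal B\,dt\,[n],
\]
where the first map is given by the characteristic function of the origin.

The Fourier transform identifies $\mathcal K$ with the dual of the $\Sigma$-analytic de Rham complex of $\cO_P$. The characteristic function of the origin becomes the Haar distribution of mass one on locally constant functions. The functional $\xi_1$ becomes the form $\bigwedge_\sigma d\log_\sigma$ on $\cO_P^\times$, extended by zero.

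Now $\log_\sigma(\gamma x)-\log_\sigma(x)=\log_\sigma(\gamma)$. So in the equivariant de Rham complex of $\cO_P^\times$, the form $d\log_\sigma$ is cohomologous to the cocycle $\gamma\mapsto\pm\log_\sigma(\gamma)$. Multiplying these classes and integrating over $\cO_P^\times$ gives the first claim.

A continuous automorphism of $\C_p$ over $R$ multiplies the chosen generator of $\Hom(\widehat\cA,\widehat{\mathbb G}_m)$ by an element of $\cO_P^\times$. Since $\xi_1$ is $\cO_P^\times$-invariant, it commutes with all such automorphisms. The second claim follows from the Ax--Sen--Tate theorem.
\end{proof}

\subsection{The global class}

Fix a prime $\ft\nmid p\,|\mu_F|$ of $F$ and put $T=\{\ft\}$. Let $\Gamma\subset F^\times$ consist of the elements that are units at $P$ and congruent to $1$ modulo $\ft$. Let $\cS$ be the module of $R$-valued Schwartz functions on the finite ad\`eles away from $P\cup T$. Let $\cS^0$ be the submodule of functions that vanish at $0$, and $\partial:R\to\cS^0[1]$ the connecting morphism of $0\to\cS^0\to\cS\to R\to0$.

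\begin{lem}\label{eis}
In the derived category of $R[\Gamma]$-modules there is a canonical morphism $\Eis:\cS^0\to\Omega[n-1]$ with $\Eis\circ\,\partial=\pm[0]$.
\end{lem}

\begin{proof}
For an integral ideal $\fa$ prime to $P$, the isogeny $\cA_\fa=\fa\otimes\cA\to\cA$ is \'etale. A non-trivial character $\omega$ of $\cO_F/\ft$ therefore defines a torsion line bundle $\mathcal L$ on $\cA$. It is canonically trivial along $\widehat\cA$ and along its translates by torsion points prime to $\ft$.

Let $X=\varprojlim_\fa\cA_\fa\times\operatorname{Spec}B$, where $\fa$ runs over the ideals prime to $P\cup T$. The group $\Gamma$ acts diagonally on $X$ and on the pull-back $\mathcal F$ of $\Omega^n_{\cA/R}\otimes\mathcal L$. On the special fibre of each $\cA_\fa$, the bundle $\mathcal L$ is a non-trivial element of $\operatorname{Pic}^0$. Hence $\mathcal F$ has no cohomology.

Let $I$ be the Godement resolution of $\mathcal F$, and $o$ the closed point of the zero section. The kernel $J$ of the surjection $I(X)\to I_o$ is then quasi-isomorphic to $\mathcal F_o[-1]$.

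Let $\mathbf t\in\widehat\cA(B)$ be the tautological point. Each $\phi\in\cS$ is a finitely supported function on the torsion sections $x$, prime to $P\cup T$, of some $\cA_\fa$. These sections are pairwise disjoint. Let $I_1\subset I(X)$ consist of the sections supported on the preimage of finitely many sections $x+\mathbf t$, and put $I_0=I_1\cap J$. The complexes $I_0$, $I_1$ and $I_1/I_0$ have cohomology only in degree $n$. The cycle class $\phi\mapsto\sum_x\phi(x)[x+\mathbf t]$ is compatible with \'etale pull-back. We thus obtain equivariant morphisms of triangles
\[
(\cS^0\to\cS\to R)[-n]\longrightarrow(I_0\to I_1\to I_1/I_0)\longrightarrow(J\to I(X)\to I_o).
\]
Define $\Eis$ by composing $\cS^0[-n]\to J\simeq\mathcal F_o[-1]$ with the restriction $\mathcal F_o\to\Omega$ to the zero section. Then $\Eis\circ\,\partial$ is, up to sign, the restriction of $[\mathbf t]$ to the zero section. This is $[0]$, because the two sections meet transversally at the origin.
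\end{proof}

\subsection{Stickelberger elements}\label{stick}

Let $\cR$ be an $R$-algebra in which $p$ is nilpotent. Let $\eta:G_F\to\cR^\times$ have open kernel and be unramified at $\ft$. Let $\xi:\Omega\to\cR$ be $R$-linear with $\xi\circ\gamma^*=\eta_P(\gamma)^{-1}\xi$.

For $v\notin P\cup T$, let $F_v^\times$ act on $\cR$-valued functions by $(\gamma f)(y)=\eta_v(\gamma)^{-1}f(\gamma y)$. Write $\mathfrak m_v=(\pi_v)$ for the maximal ideal of $\cO_v$. We use three cocycles of $F_v^\times$ with values in Schwartz functions on $F_v$.
\begin{itemize}
\item Put $z_v^\circ(\gamma)=(\gamma-1)(\eta_v1_{\mathfrak m_v\smallsetminus0})$. This cocycle is trivial on $\cO_v^\times$ and sends $\pi_v$ to $\eta_v1_{\cO_v^\times}$.
\item If $\eta_v$ is unramified, let $z_v$ be trivial on $\cO_v^\times$ and send $\pi_v$ to $1_{\cO_v}$. Then $z_v^\circ$ is cohomologous to $(1-\eta(v)^{-1})z_v$.
\item If $\eta_v=1$ and $\psi:F_v^\times\to\cR$ is a locally constant homomorphism, put $z_v^\psi(\gamma)=(\gamma-1)(\psi1_{\mathfrak m_v\smallsetminus0})$. We extend this function by the value $\psi(\gamma)$ at $0$. One has $z_v^{\ord}=z_v$.
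\end{itemize}

Let $S$ be a non-empty finite set, disjoint from $P\cup T$, such that $\eta$ is unramified outside $S\cup P$. Let $Q$ be a finite set of further places $\ell$ with $\eta_\ell=1$, each equipped with a homomorphism $\psi_\ell$. Choose a finite set $S_1\supset S\cup Q$, disjoint from $P\cup T$, that generates the ray class group modulo $\ft$.

The group $\Gamma_1=\cO^\times_{F,S_1,T}$ is free abelian of rank $n-1+|S_1|$. We orient it by the Dirichlet regulator, ordering the places as in the following cup product, and put
\[
\Theta_S(\eta;(\psi_\ell))=\Big\langle\xi\circ\Eis\Big(\bigcup_{v\in S}z_v^\circ\cup\bigcup_{\ell\in Q}z_\ell^{\psi_\ell}\cup\bigcup_{v\in S_1\smallsetminus(S\cup Q)}z_v\Big),\ [\Gamma_1]\Big\rangle\in\cR .
\]
At places outside $S_1$ we use the function $1_{\cO_v}$. The product has values in $\cS^0\otimes\cR$ because $S$ is non-empty. The twists by $\eta$ cancel on $\Gamma_1$ by reciprocity.

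By passing to limits and rescaling, we also allow $\cR$ to be complete and $\xi$ to have bounded denominators. Unless stated otherwise, $\xi=\xi_\eta$.

We say that $\eta:G_F\to\cO_{\C_p}^\times$ has \emph{weight} $d$ if the character $\tilde\eta(y)=\eta(y)\N_\Sigma(y_P)^d$ of the finite id\`eles is locally constant. Then $\tilde\eta$ is an algebraic Hecke character. For $v\in P$, define a function $\phi_v$ on $F_v/\cO_v$ by
\[
\tilde\eta_v(x)^{-1}1_{\cO_v^\times}(x)=\sum_y\phi_v(y)e_x(y).
\]
Put $e(\eta)=\prod_{v\in P}e_v(\eta)$, where
\[
e_v(\eta)=\begin{cases}1-\tilde\eta(v)/\N v&\text{if $\tilde\eta_v$ is unramified,}\\
\phi_v(\pi_v^{-f})\,\tilde\eta_v(\pi_v)^{f}&\text{if $\tilde\eta_v$ has conductor exponent $f>0$.}\end{cases}
\]
In the second case $e_v(\eta)$ is a non-zero Gauss sum.

\begin{prop}\label{theta}
The following claims are valid.
\begin{enumerate}[label=(\alph*)]
\item $\Theta_S$ is independent of $S_1$. Adding an unramified place $v$ to $S$ multiplies it by $1-\eta(v)^{-1}$. Adding a place $\ell$ with $\psi_\ell=\ord_\ell$ to $Q$ does not change it.
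\item If $\eta$ has weight $d\geq1$ and $Q=\emptyset$, then
\[
\Theta_S(\eta)=c_d\,e(\eta)\,L_{S,T}(\tilde\eta^{-1},0),\qquad c_d=\pm(d-1)!^n\varpi^d,
\]
where the sign and $\varpi\in\C_p^\times$ are independent of $\eta$, $S$ and $T$. If $d=1$ and $\tilde\eta$ is unramified at $P$, then the choice $\xi(f\,dt)=f(0)$ gives the same formula without $e(\eta)$.
\item If $\eta=1$ and $S=\{v_0\}$, then
\[
\Theta_S(1;(\psi_\ell))=\pm e(1)\,h\,\det\big((\log_\sigma)_{\sigma\in\Sigma},(\psi_\ell)_{\ell\in Q}\big).
\]
Here $h$ is the $(S\cup Q,T)$-class number and the determinant is taken on a basis of $\cO^\times_{F,S\cup Q,T}$.
\item Put $r=|Q|$, and let $Y$ be a finite set of further places. Let $\psi:G_F\to\Z/p^m$ be trivial at $S\cup P\cup T$ and unramified outside $Q\cup Y$. Assume $m$ is so large that $(1+X)^{p^m}=1$ in $\cR[X]/(X^{r+2})$. Then
\[
\Theta_{S\cup Q\cup Y}\big(\eta(1+X)^\psi\big)\equiv X^r\prod_{v\in Y}(1-\eta(v)^{-1})\cdot\Theta_S(\eta;(\psi_\ell))\mod X^{r+1}.
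\]
\end{enumerate}
\end{prop}

\begin{proof}
(a) A cocycle that is trivial on $\cO_v^\times$ and sends $\pi_v$ to $\phi_v$ is the image of the generator of $H^1(\Z,\Z[\Z])$. Suppose that $\ord_v:\Gamma_1\to\Z$ is surjective. By Poincar\'e duality and Shapiro's Lemma, the cap product of this cocycle with $[\Gamma_1]$ is $[\ker\ord_v]\otimes\phi_v$. This gives independence of $S_1$. The other claims follow from the relations between the three cocycles.

(b) Apply the same argument to all of $S_1$. With $U=\cO^\times_{F,T}$, the cap product becomes $\sum_a[U]\otimes a\phi$. Here $a$ runs over representatives of the ray class group, and $\phi$ is the product of the functions $\eta_v1_{\cO_v^\times}$ for $v\in S$ and $1_{\cO_v}$ elsewhere. Also
\[
\xi_\eta(f\,dt)=\sum_{y\in F_P/\cO_P}\ \prod_{v\in P}\phi_v(y)\cdot\Big(\prod_\sigma\partial/\partial t_\sigma\Big)^{d-1}f\,(y).
\]
This involves finitely many derivatives at torsion points, so we may compute over $\C$.

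Let $Z\subset\cA_\fa(\C)$ be the support of $\phi$. As $\mathcal L$ is acyclic, there is a unique equivariant class of degree $n-1$ on $\cA_\fa(\C)\smallsetminus Z$, with coefficients in $\Omega^n\otimes\mathcal L$, whose residue is $\phi$. Up to sign, $\Eis(\phi)$ is its germ at the origin. To write it down, consider the form
\[
\mathrm{Th}(z,r)=\bigwedge_\sigma e^{-r_\sigma|z_\sigma|^2}(\bar z_\sigma dr_\sigma+r_\sigma d\bar z_\sigma)\wedge dz_\sigma
\]
on $\C^\Sigma\times\R_{>0}^\Sigma$. It is $U$-invariant and closed for $\bar\partial+d_r$, and its integral over $\C^\Sigma$ is $\pm(2\pi i)^n$.

Form the sum $\sum_{\alpha\in F}\phi(\alpha)\omega(\alpha)\mathrm{Th}(z-\alpha,r)$, with $\omega$ extended by zero outside $\cO_\ft$, and integrate along the rays $\R_{>0}\cdot r$. The integrand decays rapidly at infinity away from $Z$. It decays rapidly at zero by Poisson summation, since $\omega$ has mean zero. The result is a closed form with Bochner--Martinelli singularities and residue $\pm\phi$. It therefore represents the class.

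Write $dz=\pm\varpi\,dt$, and put $\Phi=\phi\,\omega\prod_{v\in P}\phi_v$. Differentiating and integrating over the torus of $U$ gives $\pm\varpi^d$ times
\[
\int_{\R_{>0}^\Sigma/U}\sum_\alpha\Phi(\alpha)\prod_\sigma(r_\sigma\bar\alpha_\sigma)^de^{-r_\sigma|\alpha_\sigma|^2}\frac{dr_\sigma}{r_\sigma}
=(d-1)!^n\sum_{\alpha\in F^\times/U}\frac{\Phi(\alpha)}{\N_\Sigma(\alpha)^d|\N_\Sigma(\alpha)|^{2s}}\Big|_{s=0}.
\]
The sum over $a$ is the Tate integral of $\Phi$ against $\tilde\eta^{-1}$. Its local factor is $1$ at $v\in S$ and $\N\ft\,\eta(\ft)^{-1}-1$ at $\ft$. At $v\in P$ it is $e_v(\eta)$ times the Euler factor, and elsewhere it is the Euler factor. For the last claim, replace $\phi_v$ by $1_{\cO_v}$ for $v\in P$.

(c) The cocycle $z^\circ_{v_0}$ is the coboundary of $1_{\mathfrak m_{v_0}}$. So the cup product is the image under $\partial$ of the product of the values at $0$ of the other cocycles. These values are the $\psi_\ell$ and the $\ord_v$, and the latter contribute $h$. Now apply Lemmas \ref{eis} and \ref{origin}.

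(d) For $\ell\in Q$, subtract the coboundary of $1_{\mathfrak m_\ell}$ from $z_\ell^\circ$. The result is $X$ times the cocycle
\[
\gamma\mapsto(\gamma-1)\big(X^{-1}((1+X)^{\psi_\ell}-1)1_{\mathfrak m_\ell\smallsetminus0}\big).
\]
This cocycle takes values in Schwartz functions and reduces to $z_\ell^{\psi_\ell}$ modulo $X$. The claim now follows from (a).
\end{proof}

\section{Tame derivatives}

Fix a character $\varphi$ of $G_M$ of weight $d_0>2$ such that $\tilde\varphi$ is everywhere unramified. Let $F_\infty$ be an abelian extension of $F$ that is a finite extension of the field cut out by $\varphi$ and the cyclotomic character $\cyc$. We take $\ft$ to be unramified in $F_\infty$ and prime to the orders of its roots of unity.

\begin{lem}\label{cheb}
For each number field $L$ there is an integer $w>0$ with the following property. Let $U$ be a group of $S$-units of $L$, let $f:U\to\Z/p^m$ be a homomorphism, and let $g\in\Gal(L^{\mathrm{ab}}/L(\mu_{p^\infty}))$. Then there are degree-one primes $\fq$, with Frobenius arbitrarily close to $g^w$, such that $wf$ is reduction modulo $\fq$ followed by a surjection $\mathbb F_\fq^\times\to\Z/p^m$.
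\end{lem}

\begin{proof}
Choose $s\in G_L$ such that $a=\cyc(s)$ is an integer greater than $1$. The kernel of $L^\times/p^m\to L(\mu_{p^\infty})^\times/p^m$ is killed by $a-1$. So the Kummer characters of elements of $G_{L(\mu_{p^\infty})}$ include $(a-1)\Hom(U,\Z_p(1))$. Taking commutators with $s$, we see that the Kummer characters of elements of $G_{L^{\mathrm{ab}}}$ include $(a-1)^2\Hom(U,\Z_p(1))$.

Put $w=(a-1)^2|\mu_L|$. The $w$-th power of a lift of $g$ can then be corrected by an element of $G_{L^{\mathrm{ab}}}$ so that its Kummer character is $wf$. Now apply Chebotarev's theorem.
\end{proof}

\subsection{Derived $L$-values}

Fix a non-principal ultrafilter on $\mathbb N$. `Almost all' and limits over $i$ refer to this ultrafilter. For a complete ring $\cR=\varprojlim\cR/J$, let $\cR^*$ be the inverse limit of the ultrapowers of the rings $\cR/J$. Then $R^*$ is a complete discrete valuation ring, and $R[[\cG]]^*=R^*[[\cG]]$. The ring $\cO_{\C_p}^*$ is the valuation ring of a complete field $\mathbf C$.

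An \emph{ultraprime} is a sequence $\ell=(\ell_i)$ of primes of $F$ such that, in each finite subextension of $F_\infty/F$, almost all $\ell_i$ split completely. Sequences that agree almost everywhere are identified. For each ultraprime we choose homomorphisms $\log_\ell:F_{\ell_i}^\times\to\Z/p^{m_i}$ that are surjective on units, with $m_i\to\infty$. We put
\[
\psi_\ell=x_\ell\ord_\ell+\log_\ell
\]
for a variable $x_\ell$. Another choice of $\log_\ell$ changes the polynomials below only by an affine substitution and a unit factor.

From now on, $Q$ is a finite set of $r$ ultraprimes. Over a finite extension of $F$ in $F_\infty$ we use all ultraprimes above $Q$, with the same $\psi_\ell$. For a character $\eta$ of $\Gal(F_\infty/F)$, put
\[
\Theta_{S,Q}(\eta)=\lim_i\Theta_S(\eta;(\psi_{\ell_i})).
\]
This is a polynomial of degree at most one in each $x_\ell$. The coefficient of $x_\ell$ is $\Theta_{S,Q\smallsetminus\ell}(\eta)$. We also put $c_0=1$ and
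\[
E_\ft(\eta)=1-\N\ft\,\eta(\ft)^{-1},\qquad E_S(\eta)=E_\ft(\eta)\prod_{v\in S,\ \eta_v\text{ unramified}}(1-\eta(v)^{-1}).
\]

\begin{lem}\label{derived}
For each $\eta\neq1$ of weight $d\geq0$, $d\neq2$, there is a polynomial $D_Q(\eta)$ over $\mathbf C$, independent of $S$ and $\ft$, such that
\[
\Theta_{S,Q}(\eta)=c_d\,e(\eta)E_S(\eta)D_Q(\eta).
\]
For the second choice of $\xi$ in Proposition \ref{theta}\,(b), the same formula holds without $e(\eta)$.

If $F'/F$ is a finite subextension of $F_\infty/F$ and $\eta'\neq1$ is such a character over $F'$, then $D_Q(\eta')=\pm\prod_\eta D_Q(\eta)$, where $\eta$ runs over the extensions of $\eta'$ to $\Gal(F_\infty/F)$.
\end{lem}

\begin{proof}
Suppose first that $d\geq1$, and give the $x_\ell$ integer values. Choose $g\in\Gal(F^{\mathrm{ab}}/F(\mu_{p^\infty}))$ such that $\varphi(g)$ has infinite order. Then $\eta(g)$ also has infinite order. Let $S_0\supset S\cup P\cup T$ be a finite set that generates the class group.

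Apply Lemma \ref{cheb} to the homomorphism $-\sum_\ell\psi_{\ell_i}$ on the $(S_0\cup Q_i)$-units. By class field theory we obtain primes $\fq_i$, with Frobenius tending to $g^w$, and characters $\psi_i:G_F\to\Z/p^{m_i}$. Each $\psi_i$ is trivial at $S_0$, is unramified outside $Q_i\cup\{\fq_i\}$, and has local components $w\psi_{\ell_i}$ at $Q_i$.

Consider the element of $\C_p[\Z/p^{m_i}]$ whose value at a character $\theta$ is
\[
L_{Q_i\cup\{\fq_i\}}\big((\tilde\eta\cdot\theta\psi_i)^{-1},0\big).
\]
One has $e(\eta)E_S(\eta)\neq0$, because $|\tilde\eta(v)|=\N v^{d/2}$ and $d\neq0,2$. So Proposition \ref{theta}\,(b) shows that the coefficients of this element are bounded independently of $i$. Send the generator to $1+X$ and pass to the limit. By Proposition \ref{theta}\,(d) we obtain the power series
\[
(wX)^r(1-\eta(g)^{-w})\frac{\Theta_{S,Q}(\eta)}{c_d\,e(\eta)E_S(\eta)}+O(X^{r+1}).
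\]
Define $D_Q(\eta)$ to be the displayed fraction. The series depends only on complex $L$-values, and we may enlarge $S_0$. Hence $D_Q(\eta)$ is independent of $S$, $\ft$ and $\xi$. Over $F'$ we use the restriction of $\psi_i$, and the product formula follows from that for $L$-series.

Now let $\chi\neq1$ have finite order. As $j$ runs through the factorials, $\Theta_{S,Q}(\chi\varphi^j)$ tends to $\Theta_{S,Q}(\chi)$. We may choose $S$ with $E_S(\chi)\neq0$, and so the first claim follows by taking limits.

Let $\chi'$ be any finite-order character over $F'$, and use primes to denote quantities over $F'$. The unramified factors $e_v$ satisfy the product formula. Twisting by $\varphi^j$ multiplies each ramified factor by the $j$-th power of a constant. So there is a constant $c\neq0$ such that, for all $j\geq1$,
\begin{equation}\label{artin}
\prod_{\chi|\chi'}\frac{\Theta_{S,Q}(\chi\varphi^j)}{e(\chi)E_S(\chi\varphi^j)}=\pm c^j\,\frac{\Theta'_{S',Q}(\chi'\varphi^j)}{e'(\chi')E'_{S'}(\chi'\varphi^j)},
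\end{equation}
where $S$ may depend on $\chi$. For $Q=\emptyset$ the fractions are non-zero, by the Euler product. Replacing $j=1$ by $1+m!$ and letting $m$ grow, we find that $|c|_p=1$. Letting $j$ run through the factorials now gives the product formula in weight zero.
\end{proof}

\subsection{The derived class number formula}

Let $L/F$ be a finite subextension of $F_\infty/F$, with group $H$. For each ultraprime $\fl$ above $Q$, let $\pi_\fl$ be $h_L^{-1}$ times a generator of $\fl_i^{h_L}$, chosen $H$-equivariantly. Put
\[
U_Q=(\mathbf C\otimes\cO_L^\times)\oplus\bigoplus_\fl\mathbf C\pi_\fl,\qquad
V_Q=\Big\{y\in\mathbf C^{\Sigma_L}:\sum_\sigma y_\sigma=0\Big\}\oplus\mathbf C^{Q_L}.
\]
In the limit, the maps $\log_\sigma$ and $\psi_\fl$ define an $H$-equivariant map $\rho_Q:U_Q\to V_Q$ that depends on the $x_\ell$. Its values satisfy $\sum y_\sigma=0$ because $\varphi(\fl_i)\to1$. Let $\rho_\infty:U_Q\to V_Q$ be the Dirichlet regulator on $\cO_L^\times$, and let it send the $\pi_\fl$ to the standard basis. For $\chi\in\widehat H$ put
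\[
Z_Q(\chi)=L^*(\chi^{-1},0)\cdot\det\big(\rho_Q\rho_\infty^{-1}\mid e_\chi V_Q\big).
\]
This polynomial is independent of $L$ and satisfies the product formula of Lemma \ref{derived}, also for $\eta'=1$. Its coefficient of $x_\ell$ is $Z_{Q\smallsetminus\ell}(\chi)$.

Expanding the determinant in Proposition \ref{theta}\,(c) along the row $\sum_\sigma\log_\sigma$, and using the analytic class number formula, we obtain
\begin{equation}\label{cnf}
\Theta_{\{v_0\},Q}(1)=\pm e(1)E^*_{v_0}Z_Q(1),\qquad E^*_{v_0}=(\N\ft-1)\,d_0^{-1}\log_p\varphi(v_0)\neq0 .
\end{equation}

Call $Q$ \emph{generic for $L$} if $Z_Q(1)\neq0$ and the polynomials $Z_Q(\chi)$, for $1\neq\chi\in\widehat H$, are irreducible, pairwise non-proportional, and all involve some common variable.

\begin{lem}\label{generic}
Every $Q$ is contained in a set that is generic for $L$.
\end{lem}

\begin{proof}
Let $A_\chi$ be the matrix of $\rho_Q$ on $e_\chi U_Q$. Adding an ultraprime $\ell$ borders $A_\chi$ by a row $a_\chi$ and a column $b_\chi$ with constant entries. The new determinant is
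\begin{equation}\label{border}
(x_\ell+s_\chi)\det A_\chi-a_\chi\operatorname{adj}(A_\chi)b_\chi,
\end{equation}
where $s_\chi$ is a constant that we do not control.

We claim that $(a_\chi,b_\chi)_\chi$ can be prescribed in a Zariski-dense set. Let $y$ be a unit id\`ele of $L$, supported above $p$ and $Q_i$, whose Artin symbol is trivial on $F_\infty$. Apply Lemma \ref{cheb} to this symbol and to the $Q_i$-units of $L$. We obtain principal primes $\fl_i=(\pi)$ with $\pi$ as close to $y^{-w}$ as we like. At the same time we can prescribe $\log_\fl$ on the $Q_i$-units, in a sublattice of bounded index.

The components of $y$ above $Q_i$ are unrestricted. For $\log_py$ we may take any small element of $L\otimes\Q_p$ whose trace to $M\otimes\Q_p$ is fixed by complex conjugation and whose trace to $\Q_p$ is zero. The projections of such elements to $\mathbf C^{\Sigma_L}$ span the hyperplane $\sum y_\sigma=0$. This proves the claim.

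A general border lowers the corank of a singular $A_\chi$, and by (\ref{border}) a non-singular one stays non-singular. So we may assume that each $\det A_\chi$ is non-constant. It has degree at most one in each variable, and is therefore squarefree. Hence $\operatorname{adj}(A_\chi)$ is non-zero modulo each of its irreducible factors.

For a general border, $a_\chi\operatorname{adj}(A_\chi)b_\chi$ is thus prime to $\det A_\chi$, and (\ref{border}) is irreducible. If two of these polynomials were proportional, then $a_\chi A_\chi^{-1}b_\chi-a_{\chi'}A_{\chi'}^{-1}b_{\chi'}$ would be constant. This fails for a general border, because $A_\chi^{-1}$ is not constant.
\end{proof}

\begin{prop}\label{match}
Let $\chi$ denote a non-trivial character of $\Gal(F_\infty/F)$ of finite order.
\begin{enumerate}[label=(\alph*)]
\item For every $Q$, the products of $D_Q$ and of $Z_Q$ over the Galois orbit of $\chi$ agree up to sign.
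\item There is a $\tau\in\Z_p^\times$ such that, for all $\chi$ of $p$-power order and all $Q$,
\[
D_Q(\chi)=c(\chi)\,Z_Q(\chi^\tau),
\]
with $c(\chi)\neq0$ independent of $Q$. The number $\tau$ is unchanged when $F$ is replaced by a finite extension in $F_\infty$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $Q$ be generic for $L$. Choose a place $v_0$ that splits completely in $L$, and a place $w_0$ above it. Use (\ref{artin}) for $F'=L$ and $\chi'=1$, with $S'=\{w_0\}$ and with $S=\{v_0\}$ for the trivial character. The two factors $1-\varphi(v_0)^{-j}$ cancel. In the limit, (\ref{cnf}) gives
\[
Z_Q(1)\prod_{\chi\neq1}D_Q(\chi)=\pm\prod_{\chi\in\widehat H}Z_Q(\chi).
\]
We may cancel $Z_Q(1)$. Applying this to all subfields of $L$ proves (a) for generic $Q$. The general case follows from Lemma \ref{generic} by taking coefficients of the extra variables.

Each $D_Q(\chi)$ has degree at most one in the variable common to the $Z_Q(\chi)$. Unique factorisation therefore gives a permutation $\pi$ of $\widehat H\smallsetminus1$ with $D_Q(\chi)=c(\chi)Z_Q(\pi\chi)$. Any two generic sets lie in a third. So, by taking coefficients, $\pi$ and $c$ are independent of $Q$ and $L$, and the formula holds for every $Q$. Put $\pi1=1$. Then $\pi$ preserves each finite subgroup of characters, so $\pi\chi=\chi^{s(\chi)}$ for a unit $s(\chi)$.

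The same argument gives a permutation $\pi'$ over any finite $F'\subset F_\infty$. By the product formulas for $D_Q$ and $Z_Q$, the map $\pi$ sends the extensions of $\chi'$ to the extensions of $\pi'\chi'$. Taking for $F'$ the field cut out by $\chi_1\chi_2^{-1}$, we find that
\[
\chi_1^{s(\chi_1)}\chi_2^{-s(\chi_2)}\in\langle\chi_1\chi_2^{-1}\rangle .
\]
Suppose that $\chi_1$ and $\chi_2$ have $p$-power order and that $\langle\chi_1\rangle\cap\langle\chi_2\rangle=1$. It follows that $s(\chi_1)\equiv s(\chi_2)$ modulo the smaller of their orders.

The group $\Gal(F_\infty/F)$ has $\Z_p$-rank at least two. So any two characters are both independent, in this sense, of a third character of arbitrarily large $p$-power order. Thus $s$ is given by a single $\tau\in\Z_p^\times$. Since $\pi$ induces $\pi'$, the same $\tau$ occurs over $F'$.
\end{proof}

\section{The proof of Proposition \ref{cases}}

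\subsection{Selmer complexes}

We treat the two cases of Proposition \ref{cases} together, with the following coefficients.
\begin{enumerate}[label=(\roman*)]
\item We are in the ordinary case, $\cG$ is a pro-$p$ quotient of $\Gal(F_\infty/F)$, and $\Lambda=\Z_p[[\cG]]$. We let $\eta:G_F\to\Lambda^\times$ be the tautological character.
\item $\cG$ is a finite $p$-group quotient in which all $p$-adic places split, and $\Lambda=R[\cG]$. We let $\eta$ be $\epsilon$ times the tautological character.
\end{enumerate}

At each finite level $L$, take the fibre of the natural map from $\Z_p\otimes C^\bullet_{L,S\cup S_\infty,T}$ to the free module on the infinite places, placed in degree one. Passing to the limit and extending scalars gives a perfect complex $C_S$ of $\Lambda$-modules (cf.\ \cite[\S\,2.2]{BKS2}). It is the Selmer complex of $\eta^{-1}\cyc$, shifted by one. Its local conditions are relaxed at $S$, strict at $\ft$, and given by units elsewhere. Here $S$ must contain the ramified places, so in case (i) we use $C_{S\cup P}$.

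For an unramified place $v\notin S\cup T$ there is a triangle
\begin{equation}\label{triangle}
C_S\to C_{S\cup v}\to\big[\Lambda\xrightarrow{1-\eta(v)^{-1}}\Lambda\big].
\end{equation}
There is a similar triangle for the condition at $\ft$, with differential $E_\ft(\eta)$. The induced isomorphisms of determinants preserve zeta elements \cite[\S\,3]{BKS}. We use them to transport a fixed basis $\fz$ of the determinant, which also fixes $\lambda$.

In case (i), put $C_P=\bigoplus_{v\in P}R\Gamma(F_v,\eta^{-1}\cyc)[1]$ and let $\widetilde C$ be the fibre of $C_{S\cup P}\to C_P$. In case (ii), let $C_P$ be the tensor product of $\Lambda$ with the $R$-lattice spanned by $(\log_\sigma)_\sigma(\cO_P^\times)$, and let $\widetilde C$ be the fibre of $C_S\to C_P$. Fix a basis $\fz_P$ of $\Det(C_P)$.

In both cases $\widetilde C$ has Euler characteristic zero. Since $S$ is non-empty, its reduction modulo the maximal ideal is acyclic outside degrees $0$ and $1$. So $\widetilde C$ is represented by a square matrix $A$, in bases that we choose to induce $\fz\otimes\fz_P^{-1}$.

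Modulo an open ideal of $\Lambda$, the character $\eta$ is trivial at $Q_i$ for almost all $i$. Relaxing the condition at $Q_i$ then replaces $A$ by $\left(\begin{smallmatrix}A&A'\\0&0\end{smallmatrix}\right)$, by (\ref{triangle}). The local pairing with $\psi_{\ell_i}$ defines a linear form on the term of degree zero. Its part $\ord_{\ell_i}$ is the new coordinate belonging to $\ell_i$. Replace the zero rows by these forms, and let $b_Q$ be the limit of the determinants.

Thus $b_Q$ is a polynomial in the $x_\ell$ over $\Lambda^*$. Adding an unramified place $v$ to $S$ multiplies it by $1-\eta(v)^{-1}$. The ratio $b_Q/E_\ft(\eta)$ is independent of $\ft$.

\begin{lem}\label{selmer}
The following claims are valid.
\begin{enumerate}[label=(\alph*)]
\item If $\chi$ is a specialisation of $\eta$ of finite order with $E_S(\chi)\neq0$, then
\[
b_Q(\chi)=\pm c_P(\chi)\lambda(\chi)^{-1}E_S(\chi)Z_Q(\chi).
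\]
Here $c_P(\chi)\neq0$ depends only on $\chi_P$ and the specialisation of $\fz_P$. For $\chi=1$ and $S=\{v_0\}$, the same holds with $E^*_{v_0}$ in place of $E_S(\chi)$. In case (i) one has $|c_P(1)|=|e(1)/\sqrt D|$.
\item Let $\theta$ be a specialisation of $\eta$ with values in a local or finite field. Suppose that $\theta_v\neq1$ for all $v\in S$ and that $E_\ft(\theta)\neq0$. In case (i), suppose also that $S\cup P$ contains all $p$-adic places and that $\theta_v\neq\cyc$ for all $v\in P$. Then $b_Q(\theta)$ is a non-zero constant for some $Q$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Specialise at $\chi$ and invert $p$. Use (\ref{triangle}) to remove the places of $S$, keeping $v_0$ if $\chi=1$. In case (i), remove the valuations at $P$ from both $C_{S\cup P}$ and $C_P$ in the same way. This identifies $\widetilde C$ with the map from global units to local units at $P$, and identifies the bordered matrix with $\rho_Q$ (with the extra column for $v_0$ if $\chi=1$).

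By the definition of $\lambda$, the basis $\fz$ contributes $\lambda(\chi)^{-1}$ times the element whose Dirichlet regulator is $L^*_{S,T}(\chi^{-1},0)$. The basis $\fz_P$ contributes the form $c_P(\chi)\bigwedge_\sigma\log_\sigma$. This proves the formula.

In case (i), evaluate $c_P(1)\bigwedge_\sigma\log_\sigma$ on a basis of $1+p^a\cO_P$, for large $a$. Up to a unit, the result is the index $e(1)p^{an}$ of this group in $\cO_P^\times$. The value of $\bigwedge_\sigma\log_\sigma$ is $p^{an}\sqrt D$ up to a unit, which gives the last claim.

(b) The hypotheses ensure that each local condition has the full local $H^0$, has $H^1$ injecting into the local $H^1$, and has no $H^2$. They also give $\theta\neq1,\cyc$. By Poitou--Tate duality, $\ker\theta(A)$ is a subspace of $H^1(F,\theta^{-1}\cyc)$, and the dual of $\operatorname{coker}\theta(A)$ is a subspace of $H^1(F,\theta)$. Both have the same dimension $s$. Both restrict injectively to $G_{F_\infty}$, because $F_\infty/F$ is abelian.

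For $g\in G_{F_\infty}$, choose an ultraprime whose Frobenius tends to $g$. Up to non-zero scalars, its row is evaluation at $g$ on the first space. By the reciprocity law, its column is evaluation at $g$ on the second space.

A group is not the union of two proper subgroups. We can therefore choose $g_1,\dots,g_s$ successively so that evaluation at these elements is injective on both spaces. The resulting bordered determinant is non-zero and independent of its lower right block.
\end{proof}

\subsection{The proof in case (i)}

Let $M\subset F$ be imaginary quadratic with $p$ split. We choose $F_\infty$ to contain $K$ and a quadratic extension of $F$ in which some place of $P$ splits.

Let $\cG$ be any pro-$p$ quotient of $\Gal(F_\infty/F)$ of rank two. Every $p$-adic place has open decomposition group in $\cG$, and every finite place has infinite decomposition group. Put
\[
\widetilde\Lambda=R^*[[\cG]],\qquad a_Q=\Theta_{S,Q}(\eta)/\sqrt D,\qquad E_\ft=E_\ft(\eta).
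\]
The coefficients of $a_Q$ lie in $\widetilde\Lambda$.

The finite-order characters with $E_S(\chi)\neq0$ are Zariski-dense. Proposition \ref{match}\,(b) and Lemmas \ref{derived}, \ref{generic} and \ref{selmer}\,(a) therefore give a unique $u$ in the total quotient ring of $\widetilde\Lambda$ such that
\begin{equation}\label{u}
a_Q/E_\ft=u\cdot[\tau](b_Q/E_\ft)\qquad\text{for all }Q.
\end{equation}
The element $u$ is independent of $\ft$. Adding $v$ to $S$ multiplies it by the unit $(1-\eta(v)^{-1})/(1-\eta(v)^{-\tau})$.

\begin{lem}\label{mc}
One has $u\in\widetilde\Lambda^\times$ and $\tau=1$. For each character $\chi$ of $\cG$ of finite order, the product of $u$ over its Galois orbit agrees up to sign with the product of $\lambda\,e/(\sqrt D\,c_P)$.
\end{lem}

\begin{proof}
\emph{Integrality.} The ring $\widetilde\Lambda$ is Cohen--Macaulay, so it suffices to show that $u$ is integral at each prime $\fq$ of height one. By Chebotarev's theorem we can choose $\ft$ such that neither $E_\ft$ nor $[\tau]E_\ft$ lies in $\fq$. Let $\fq_0=\Lambda\cap[\tau]^{-1}\fq$. It is enough to find $Q$ with $b_Q\not\equiv0\bmod\fq_0$.

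If $p\in\fq$, apply Lemma \ref{selmer}\,(b) to the character $\cG\to\mathbb F_p[[X]]^\times$ of the cyclotomic $\Z_p$-extension.

If $p\notin\fq$, then $\fq$ belongs to one character of the torsion subgroup of $\cG$. We divide by the kernel of that character and remove from $S$ the places that have become unramified. The remaining places of $S$ prime to $p$ are then ramified for every $\overline\Q_p$-point $\theta$ of $\Lambda/\fq_0$. Infinitely many such points satisfy $E_\ft(\theta)\neq0$. Only finitely many violate the conditions at $p$-adic places, because their decomposition groups are open. So Lemma \ref{selmer}\,(b) applies again.

\emph{Values.} Suppose that $\chi=1$ or $\tau=1$. Add to $S$ an unramified place $v_0$, with $\chi(v_0)\neq1$ if $\chi\neq1$. Restrict (\ref{u}) to the twists of $\chi$ by characters of the $\Z_p$-extension defined by $\varphi$. This extension is unramified outside $P$, and no finite place splits completely in it. We may therefore cancel the Euler factors at the places of $S\smallsetminus v_0$ where $\chi$ is unramified. This changes $u$ by a unit, which is $1$ if $\tau=1$.

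Now evaluate at $\chi$ for a generic $Q$. With the convention $D_Q(1)=Z_Q(1)$ suggested by (\ref{cnf}), we find that
\begin{equation}\label{value}
u(\chi)=\pm\frac{e(\chi)}{\sqrt D\,c_P(\chi)}\,\lambda(\chi)\,\frac{D_Q(\chi)}{Z_Q(\chi)},
\end{equation}
up to that unit. By Lemmas \ref{lambda}\,(b) and \ref{selmer}\,(a), $u(1)$ is a unit. Since $\widetilde\Lambda$ is local, $u$ is a unit.

\emph{The exponent.} By Proposition \ref{match}\,(b), to compute $\tau$ we may replace $F$ by a finite extension in $F_\infty$. So we may assume that $\mu_p\subset F$ and $|P|\geq2$. Then $\cyc$ is a character of $\cG$.

Consider the line of characters $\cyc\theta$, where $\theta$ comes from the $\Z_p$-extension of $M$ that is unramified at the place below $P$. Infinitely many of them have weight one, and for these $e(\cyc\theta)=\prod_{v\in P}(1-\theta(v))$. The functional $\xi(f\,dt)=f(0)$ can be used along the whole line. By Lemma \ref{derived}, the restriction of $a_Q$ to the line is therefore divisible by $\prod_{v\in P}(1-\theta(v))$. So it has at least a double zero at $\theta=1$, whereas $E_\ft$ has a simple zero there.

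Suppose that $\tau\neq1$. Then $\cyc^\tau$ satisfies the hypotheses of Lemma \ref{selmer}\,(b). So for some $Q$ the right hand side of (\ref{u}) is finite and non-zero at $\cyc$, while the left hand side vanishes there along the line. Hence $\tau=1$. The last claim now follows from (\ref{value}) and Proposition \ref{match}\,(a).
\end{proof}

It remains to remove the local factors. Take $\cG$ to surject onto $G$. Choose $\fz_P$ to lift a basis over $\Z_p[G]$ that depends only on the homomorphisms $G_{F_v}\to G$ for $v\in P$. By Lemma \ref{mc},
\[
(\nu_{K/F}\cdot\alpha_P)^2\in R^*[G]^\times
\]
for a function $\alpha_P$ on $\widehat G$ that depends only on these homomorphisms. If they are all trivial, we can take the basis to be defined over $\Z_p$. Then $\alpha_P$ is a constant, and it is a unit by Lemma \ref{selmer}\,(a).

By the Grunwald--Wang theorem, there is a $G$-extension $K'/F$ with the same local homomorphisms as $K/F$ at $P$, in which all other $p$-adic places split completely. Then $(\nu_{K/F}/\nu_{K'/F})^2$ is a unit of $R^*[G]$.

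Now apply the above to $K'/F$ with the conjugate CM type. This replaces $P$ by its complement among the $p$-adic places, and shows that $\nu_{K'/F}^2$ is a unit. Lemma \ref{lambda}\,(d) completes the proof in case (i). \qed

\subsection{The proof in case (ii)}

Here $p$ need not be ordinary, and we only know that $\xi_1$ has bounded denominators. We remove them by lifting $G$ to groups of large exponent. Let $m$ be the rank of $G$, and fix a surjection $\Z_p^m\to G$ adapted to a decomposition into cyclic factors.

\begin{lem}\label{lift}
For every large $j$, the homomorphism $G_F\to G$ lifts to a surjection onto $\cG_j=(\Z/p^j)^m$ that is trivial at all $p$-adic places and is ramified only at places $\fq$ with $\epsilon(\fq)=-1$.
\end{lem}

\begin{proof}
It suffices to lift an unramified character $\chi:G_F\to\Z/p^a$ that is trivial at the $p$-adic places. Let $S_0$ contain these places and generate the class group, and let $U$ be the group of $S_0$-units. Write $\chi_v=n_v\ord_v$ for $v\in S_0$, with $n_v\in\Z$ and $n_v=0$ for $v\mid p$. By reciprocity, $\sum_vn_v\ord_v=p^af$ on $U$ for a homomorphism $f:U\to\Z$.

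As $p$ is odd, $F^\times/p^j$ injects into $F(\mu_{p^j})^\times/p^j$. Moreover $F_\epsilon$ is not contained in $F(\mu_{p^j},U^{1/p^j})$. So there is a prime $\fq$ with $\epsilon(\fq)=-1$ and a homomorphism $l:\mathbb F_\fq^\times\to\Z/p^j$ that induces $-f$ on $U$. The local components $n_v\ord_v$ and $p^al$ define the required lift.
\end{proof}

Apply the construction of $b_Q$ to $\cG=\cG_j$, with $F_\infty$ large enough. Take $\fz_P$ to be a fixed basis defined over $R$, so that $c_P$ is a constant independent of $j$. Take $\fz$ to lift a fixed basis over $\Z_p[G]$.

By Lemma \ref{lift} we can choose $S$ so that $\epsilon_v\neq1$ for all $v\in S$. Since $F_\epsilon\not\subset F(\mu_p)$, we can choose $\ft$ with $\epsilon(\ft)\N\ft\not\equiv1\bmod p$. Apply Lemma \ref{selmer}\,(b) to the reduction of $\epsilon$ modulo $p$, and put all $x_\ell$ equal to $0$. We obtain a set $Q$ for which $b_Q$ is a unit of $R^*[\cG_j]$. Define
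\[
u_j=\frac{c_P}{e(1)}\cdot\frac{\Theta_{S,Q}(\eta)}{b_Q}.
\]
Since $\eta_P=1$, we have $\xi_\eta=\xi_1$. So by Lemma \ref{origin}, $u_j$ lies in $p^{-c}R^*[\cG_j]$ for an integer $c$ independent of $j$.

By Lemmas \ref{derived} and \ref{selmer}\,(a) and Proposition \ref{match}\,(a), the product of $u_j$ over the Galois orbit of a character $\chi$ of $\cG_j$ is $\pm\prod\lambda(\chi\epsilon)$, taken over the same orbit. This is a unit, by Lemma \ref{lambda}\,(b).

Taking the limit over $j$ gives an element $u$ of $R'[[\Z_p^m]][1/p]$, where $R'=R^{**}$ is again a complete discrete valuation ring. Its products over Galois orbits are units.

Let $f$ be the image of $u$ under a surjection $\Z_p^m\to\Z_p$. By Weierstrass preparation, the product of $f$ over the characters of order $p^a$ has valuation $\mu\,p^{a-1}(p-1)+l$ for large $a$. Here $\mu$ is the least valuation of a coefficient of $f$, and $l$ is a constant. Hence $\mu=0$, and $f$ is integral.

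Suppose that $u$ is not integral. Multiply it by the least power of a uniformiser that makes it integral. Its reduction is then a non-zero power series that is killed by every surjection $\Z_p^m\to\Z_p$. This is impossible, by induction on $m$: for $m\geq2$, a non-zero series is divisible by only finitely many of the infinitely many non-associate primes $\gamma-1$ with $\gamma\in\Z_p^m$ primitive.

So $u$ is integral. Let $\bar u$ be its image in $R'[G]$. Then $\prod_{a\in(\Z/q)^\times}[a]\bar u$ agrees with $\nu^\epsilon_{K/F}$ up to sign at each character. Lemma \ref{lambda}\,(d) completes the proof of Proposition \ref{cases}. \qed

\section{The proofs of Theorems \ref{main1} and \ref{main2}}\label{final}

\begin{proof}[Proof of Theorem \ref{main1}]
Let $\mathcal P$ be the set of places of $k$ that divide $p$ or ramify in $K$. Choose an imaginary quadratic field $E\not\subset K(\mu_p)$ in which all rational primes below $\mathcal P$ split. Let $\epsilon$ be the character of $kE/k$, and $c$ the generator of its Galois group.

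By the Grunwald--Wang theorem, there is a homomorphism $\alpha:G_{kE}\to G$ with the following property. For each $v\in\mathcal P$, it agrees with $G_k\to G$ at one place above $v$ and is trivial at the other. The homomorphism $\alpha/\alpha^c$ cuts out a Galois extension $N/k$ with group $W\rtimes\langle c\rangle$, where $W$ is an abelian $p$-group on which $c$ acts by inversion.

Put $F=N^{\langle c\rangle}$. The maximal abelian subextension of $N/k$ is $kE$, so $N\cap K(\mu_p)=k$. Hence $\Gal(KF/F)=G$ and $E\not\subset F(\mu_p)$. For $v\in\mathcal P$, each completion of $F$ above $v$ equals the corresponding completion of $N$, and so equals the completion of $K$. Thus $KF/F$ is unramified and split at all $p$-adic places.

By Proposition \ref{cases}, the elements $\nu_{KE/kE}$, $\nu_{KN/N}$ and $\nu^\epsilon_{KF/F}$ lie in $\Z_p[G]^\times$. The character $\Ind_F^k(1-\epsilon)$ vanishes on $W$ and equals $2$ elsewhere, so it is $1-\epsilon$. Therefore
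\[
2\cdot1=\Ind_{kE}^k1+\Ind_N^k1-2\Ind_F^k\epsilon .
\]
Multiply this by the characters of $G$ and apply Lemma \ref{lambda}\,(a) to $KN/k$. We obtain
\[
\nu_{K/k}^2=\nu_{KE/kE}\cdot\nu_{KN/N}\cdot(\nu^\epsilon_{KF/F})^{-2}\in\Z_p[G]^\times .
\]
The theorem follows from Lemma \ref{lambda}\,(c) and (d).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
By Tate's theorem, $\fI_{K/k}$ lies in $\Q[G]$ and is trivial away from $p$. Represent $\lambda=\lambda_{K/k}$ as in Lemma \ref{lambda}\,(a) for $K/\kappa$. The hypothesis gives $\Ind\chi^j=\Ind\chi$, and so $[j]\lambda=\lambda$ for all $j$ prime to $p$. Theorem \ref{main1} now shows that $\lambda^{p-1}\in\Z_p[G]^\times$. This proves (a).

The values of $\lambda$ lie in $\Z_p^\times$. Write $\lambda=\delta\lambda_1$, where $\delta$ has values in $\mu_{p-1}(\Z_p)$ and $\lambda_1$ has values in $1+p\Z_p$. Then $\lambda_1$ is a limit of powers of $\lambda^{p-1}$, so it lies in $\Z_p[G]^\times$. Hence $\Z_p\otimes\fI_{K/k}$ is generated by $\delta$, and we may assume that $\delta(1)=1$.

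For $\chi\neq1$, the value $\delta_L=\delta(\chi)$ depends only on the field $L$ cut out by $\chi$. If the eTNC holds for $L/k$, then the image of $\delta$ lies in $\Z_p[\Gal(L/k)]$. This forces $\delta_L\equiv1\bmod p$, and so $\delta_L=1$. If this holds for every $L$, then $\fI_{K/k}=\Z[G]$. The converse is clear, and this proves (b).
\end{proof}

\end{document}
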